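\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\ga}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\pic}{\mathrm{Pic}}
\newcommand{\pics}{\mathrm{Pic}^{\mathrm{str}}}
\newcommand{\spec}{\mathrm{Spec}\,}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\numberwithin{equation}{subsection}

\title{Algebraic groups with several components and the differential Abhyankar conjecture}
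\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a smooth affine curve $X$ over an algebraically closed field $k$ of characteristic $p>0$, we study the linear algebraic groups, connected or not, that are monodromy groups of stratified bundles on $X$. When $k\neq\Fbar_p$, we show that every embedding problem whose kernel is generated by unipotent elements has a surjective solution. This proves the differential Abhyankar conjecture of Matzat and van der Put over these fields and gives the complete list of monodromy groups. Over $\Fbar_p$, where the conjecture fails, we determine the monodromy groups on the affine line.\\

{\bf Keywords:} Algebraic groups, stratified bundles, Abhyankar's conjecture.

{\bf MSC classes (2020):} 14H30, 12H05, 14G17, 20G15.
\end{abstract}

\section{Introduction}
The Galois groups of \'etale covers of an affine curve in positive characteristic are described by a theorem of Raynaud and Harbater, formerly Abhyankar's conjecture (cf.~\cite{Ray}, \cite{Har94}). Let $k$ be an algebraically closed field of characteristic $p>0$ and let $X$ be the complement of $r\geq1$ points in a smooth connected projective curve of genus $g$. For a finite group $F$, denote by $p(F)$ the subgroup generated by the elements of $p$-power order. Then $F$ is a quotient of $\pi_1(X)$ if and only if $F/p(F)$ is one, that is, if and only if $F/p(F)$ can be generated by $2g+r-1$ elements.\\

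The same question makes sense for linear algebraic groups. Covers are then replaced by \emph{stratified bundles}, also known as iterative differential modules without singularities on $X$, which play the role of linear differential equations in characteristic $p$. Let us say that a smooth affine $k$-group $G$ \emph{occurs on $X$} if it is the monodromy group (or differential Galois group) of such a bundle, and let $p(G)$ be the closed subgroup generated by the elements of $p$-power order. The \emph{differential Abhyankar conjecture} of Matzat and van der Put (cf.~\cite{MvdP}) is the following assertion:
\begin{equation}\label{conj}
G\text{ occurs on }X\quad\Longleftrightarrow\quad G/p(G)\text{ occurs on }X.\tag{A}
\end{equation}
For finite $G$ this is the theorem above. The case of connected $G$ is due to Matzat and van der Put (see also R\"oscheisen's thesis \cite{Ros}).\\

These two cases do not add up to the general one. The extension
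\[1\to G^\circ\to G\to F\to 1\]
need not split. Moreover, the $F$-cover cannot be chosen independently of $G^\circ$, since it must carry stratified line bundles on which $F$ acts as it does on the characters of $G^\circ$. In fact, R\"oscheisen observed that $\gm\rtimes\Z/2\Z$ contradicts \eqref{conj} on the affine line over $\Fbar_2$. There is no such obstruction if new singular points are allowed, as Ernst showed by solving all embedding problems over the function field (cf.~\cite{Ern}). To our knowledge, \eqref{conj} has remained open for non-connected groups over the fields $k\neq\Fbar_p$.\footnote{The contents of \cite{MvdP}, \cite{Ros} and \cite{Ern} are recalled from memory, for context and attribution. No proof below depends on them.}

We prove here that \eqref{conj} holds for every $G$ and every $X$ as soon as $k\neq\Fbar_p$. The resulting criterion is explicit. For instance, if $2g+r-1\geq2$, then \emph{$G$ occurs on $X$ if and only if the finite group $G/G^\circ$ does}.

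Our starting point is Lucchini Arteche's treatment of extensions with finite quotient (cf.~\cite{LA}), which builds on Springer's d\'evissage of nonabelian $H^2$ (cf.~\cite{Spr}) and sharpens a lemma of Borel and Serre (cf.~\cite[Lem.~5.11]{BS}, see also \cite{Bri}). There, the kernel of an extension is shrunk by taking normalizers of subgroups that are unique up to conjugacy, and a torus is then replaced by a finite group of torsion points. We use the first idea to lift stratified torsors. We use the second one to split extensions by tori, and also to turn the search for a suitable $F$-cover into a problem on finite groups, to which a theorem of Pop applies.\\

The text is organized in the following way.

In section \ref{sec torsors}, we recall the notion of stratified torsor (\S\ref{sec strat}) and describe the stratified line bundles on a Galois cover (\S\ref{sec char}). After some lemmas on twisted groups (\S\ref{sec twisted}), we show that stratified torsors lift along any extension of smooth affine groups (\S\ref{sec lift}). We then show how to enlarge the monodromy group of a lift by a connected normal subgroup without characters (\S\ref{sec twist}).

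In section \ref{sec embedding}, we prove our main result (Theorem \ref{thm main}): if $k\neq\Fbar_p$ and $N=p(N)$ is a normal subgroup of $G$, then any realization of $G/N$ on $X$ extends to a realization of $G$ on $X$.

In section \ref{sec class}, we deduce the list of groups that occur on $X$ when $k\neq\Fbar_p$ (Theorem \ref{thm list}), and the list for the affine line over $\Fbar_p$ (Theorem \ref{thm line}). The latter shows that \eqref{conj} fails over $\Fbar_p$ for every $p$.

\section{Stratified torsors and extensions of algebraic groups}\label{sec torsors}
We keep $k$, $X$, $g$ and $r$ as above and fix a point $x\in X(k)$. In this section $k$ may be equal to $\Fbar_p$. A \emph{$k$-group} is a smooth affine algebraic group over $k$, and a \emph{$k$-subgroup} is a smooth closed subgroup. We write $\pi_0(G)=G/G^\circ$, and $R_u(G)$ for the unipotent radical. The character group of an affine group scheme $H$ is denoted by $\widehat H$. For homomorphisms of affine group schemes, images are schematic and ``surjective'' means faithfully flat. Cohomology is \'etale cohomology, and $M_\Q$ stands for $M\otimes_\Z\Q$.

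\subsection{Stratified bundles and stratified torsors}\label{sec strat}
The references for this subsection are \cite{Gie} and \cite{dS}. Let $R=\cO(X)$ and let $K$ be its fraction field. Put $R_n=R^{p^n}$, $K_n=K^{p^n}$ and $X_n=\spec R_n$. We get a tower of smooth affine $k$-curves
\[X=X_0\to X_1\to X_2\to\cdots,\]
and we denote by $x_n$ the image of $x$ in $X_n$. By a theorem of Katz, a stratified bundle on $X$ amounts to a sequence of vector bundles $E_n$ on $X_n$ with isomorphisms $E_{n+1}|_{X_n}\to E_n$. We take this as a definition. These objects form a Tannakian category over $k$, with fibre functor $(E_n)\mapsto E_0(x)$. We denote its group scheme by $\pi$. Thus a $k$-group $G$ occurs on $X$ if and only if there is a surjection $\pi\to G$. Note that a subobject of a stratified bundle is determined by its fibre at $x$.

\begin{defi}
Let $G$ be a $k$-group. A \emph{stratified $G$-torsor} on $X$ is a sequence of $G$-torsors $P_n\to X_n$ with isomorphisms $\sigma_n:P_{n+1}|_{X_n}\to P_n$. It is \emph{pointed} if a $k$-point of $P_0$ above $x$ is given.
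\end{defi}

Torsors under $G$ on $X_n$ are equivalent to exact tensor functors from representations of $G$ to vector bundles on $X_n$ (cf.~\cite[\S2]{Nor}). Hence homomorphisms $\pi\to G$ correspond, functorially in $G$, to isomorphism classes of pointed stratified $G$-torsors. The maps $X_n\to X_{n+1}$ are universal homeomorphisms, so for finite $G$ a stratified torsor is just an \'etale $G$-torsor on $X$. In particular, surjections from $\pi$ and from $\pi_1(X,x)$ onto a finite group are the same thing.

\subsection{Characters over a Galois cover}\label{sec char}
Let $\varphi:\pi\to F$ be a surjection onto a finite group, let $Y\to X$ be the corresponding connected cover and put $\pi_Y=\ker\varphi$. Representations of $\pi_Y$ are equivalent to modules over the algebra $\cO(F)$ in the category of representations of $\pi$. This algebra corresponds to $\cO(Y)$, so they are equivalent to stratified bundles on $Y$. In particular, $\widehat{\pi_Y}$ is the group $\pics(Y)$ of classes of stratified line bundles on $Y$, and the action of $F$ by conjugation is the one induced by its action on $Y$.

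Denote by $\bar Y$ the smooth completion of $Y$, by $J$ its Jacobian and by $D$ the group of divisors of degree $0$ supported on $\bar Y\smallsetminus Y$. The following description goes back to \cite{MvdP}.

\begin{lem}\label{lem pic}
There is an $F$-equivariant exact sequence
\[0\to\varprojlim J(k)\to\pics(Y)\to(D\otimes\Z_p)/D\to0,\]
where the transition maps in the limit are multiplication by $p$.
\end{lem}

\begin{proof}
Identify $\cO(Y)$ with $\cO(Y)^{p^n}$ by the $p^n$-th power map. A stratified line bundle becomes a sequence of line bundles $L_n$ on $Y$ with isomorphisms $L_{n+1}^{p}\to L_n$. Extend each $L_n$ to a bundle $\bar L_n$ of degree $0$ on $\bar Y$. The given isomorphisms extend to isomorphisms $\bar L_{n+1}^p\to\bar L_n(d_n)$ for unique $d_n\in D$. Any other choice of extensions has the form $\bar L_n(e_n)$ with $e_n\in D$, and it replaces $d_n$ by $d_n+pe_{n+1}-e_n$. The class of $\sum p^nd_n$ in $(D\otimes\Z_p)/D$ is therefore well defined. This gives the map on the right. It is onto, since $J(k)$ is divisible and hence every sequence $(d_n)$ is attained.

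If $\sum p^nd_n\in D$, then the elements $e_n=\sum_{i\geq n}p^{i-n}d_i$ lie in $D$, and they give the unique choice of extensions for which all the $d_n$ vanish. The kernel is thus the group of stratified line bundles on $\bar Y$. This group is $\varprojlim J(k)$, because isomorphisms of line bundles on $\bar Y$ are unique up to $k^*$, which is divisible.
\end{proof}

Put $V_pJ=(\varprojlim J(k)[p^n])_\Q$. Since $\Q[F]$ is semisimple, we obtain an isomorphism of $\Q[F]$-modules
\begin{equation}\label{eq pic}
\pics(Y)_\Q\cong J(k)_\Q\oplus V_pJ\oplus\big(D_\Q\otimes_\Q(\Q_p/\Q)\big).
\end{equation}
For a prime $\ell\neq p$, let $\Lambda_\ell(Y)$ be the maximal abelian pro-$\ell$ quotient of $\pi_1(Y)$. It is a free $\Z_\ell$-module of finite rank, and there is the usual isomorphism of $\Q_\ell[F]$-modules
\begin{equation}\label{eq lambda}
\Lambda_\ell(Y)_\Q\cong V_\ell J\oplus(D\otimes\Q_\ell).
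\end{equation}

\begin{defi}
An irreducible $\Q[F]$-module is \emph{$Y$-admissible} if it embeds in $\pics(Y)_\Q$. A $\Z[F]$-lattice $M$ is $Y$-admissible if all the irreducible constituents of $M_\Q$ are.
\end{defi}

In the next statement, a finite $F$-module is viewed as a locally constant sheaf on $X$ by means of $Y$.

\begin{pro}\label{pro adm}
Let $V$ be an irreducible $\Q[F]$-module and let $\varepsilon\in|F|^{-1}\Z[F]$ be the corresponding central idempotent.
\begin{enumerate}
\item If $V$ is $Y$-admissible, it has infinite multiplicity in $\pics(Y)_\Q$.
\item If $k\neq\Fbar_p$, then $V$ is $Y$-admissible if and only if $\varepsilon\Lambda_\ell(Y)_\Q\neq0$.
\item If $k=\Fbar_p$ and $V_0\subset V$ is an $F$-stable lattice, then $V$ is $Y$-admissible if and only if $H^1_c(X,S)\neq0$ for some composition factor $S$ of $V_0/pV_0$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $J_V$ be the image of the endomorphism $|F|\varepsilon$ of $J$. It is an abelian variety and $\varepsilon J(k)_\Q=J_V(k)_\Q$. This space is zero if $k=\Fbar_p$. If $k\neq\Fbar_p$, the group of $k$-points of a nonzero abelian variety has infinite rank (cf.~\cite[Thm.~10.1]{FJ}). The image of $\varepsilon$ on each of the other two terms of \eqref{eq pic} is also either zero or of infinite dimension over $\Q$. This proves 1.

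If $k\neq\Fbar_p$, we see that $V$ is $Y$-admissible if and only if $J_V\neq0$ or $\varepsilon D_\Q\neq0$. Then 2 follows from \eqref{eq lambda}.

Assume that $k=\Fbar_p$. The space $H^1_c(Y,\Q_p)$ is an extension of $H^1(\bar Y,\Q_p)$, which is dual to $V_pJ$, by the dual of $D\otimes\Q_p$. Since $V$ is self-dual, \eqref{eq pic} shows that $V$ is $Y$-admissible if and only if
\[(H^1_c(Y,\Q_p)\otimes_\Q V)^F=H^1_c(X,V\otimes_\Q\Q_p)\]
is nonzero. We compute this space as in \cite{Cre}. For a finite locally constant $p$-primary sheaf $S$, we have $H^0_c(X,S)=0$ because $X$ is not proper. We have $H^2_c(X,S)=0$ because the completion of $X$ has $p$-cohomological dimension $\leq1$ (cf.~\cite[X, Cor.~5.2]{SGA4}). Hence $S\mapsto H^1_c(X,S)$ is an exact functor with finite values. It follows that $\varprojlim H^1_c(X,V_0/p^nV_0)$ is a free $\Z_p$-module of rank $\dim H^1_c(X,V_0/pV_0)$, and that this number is the sum of the $\dim H^1_c(X,S)$ over the composition factors. This proves 3.
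\end{proof}

\subsection{Twisted groups over an affine curve}\label{sec twisted}
Let $G$ be a $k$-group acting by group automorphisms on a $k$-group $N$, and let $P\to X$ be a $G$-torsor. The twist $\cN=P\times^GN$ is a smooth affine $X$-group scheme. Since $G$ is smooth, $\cN_K$ becomes isomorphic to $N$ over a separable extension of $K$. The results of this subsection apply of course to each $X_n$ as well.

We use two facts due to Tits (cf.~\cite[Thms.~B.2.5, B.3.4]{CGP}). A smooth connected unipotent $K$-group which becomes split over a separable extension is split, hence is an affine space as a variety. If it becomes a vector group over such an extension, then it is a vector group.

We also use the following way of clearing denominators. Let $u:\A^d_K\to\cN_K$ be a morphism with $u(0)=1$. Choose finitely many generators of the $R$-algebra $\cO(\cN)$ that vanish on the unit section. Their pullbacks are polynomials without constant term. Hence, for a suitable nonzero $c\in R$, the map $t\mapsto u(ct)$ extends to an $X$-morphism
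\begin{equation}\label{eq scale}
u_c:\A^d_X\to\cN,
\end{equation}
which sends the zero section to the unit section.

\begin{lem}\label{lem dense}
Assume that $N$ is connected and $\widehat N=0$. Then the group of sections $b\in\cN(X)$ with $b(x)=1$ is Zariski dense in $\cN_K$.
\end{lem}

\begin{proof}
The twist of $R_u(N)$ is a split unipotent normal subgroup of $\cN_K$ with semisimple quotient. Since $K$ is a $C_1$ field, this quotient is quasi-split by Steinberg's theorem (cf.~\cite[8.6]{BSp} for imperfect fields). Let $U^+,U^-\subset\cN_K$ be the preimages of the unipotent radicals of two opposite Borel $K$-subgroups. They are split unipotent and they generate $\cN_K$.

Choose an isomorphism of varieties $u:\A^d_K\to U^\pm$ with $u(0)=1$. If all the coordinates of $t\in R^d$ vanish at $x$, then $u_c(t)$ is a section of $\cN$ which is trivial at $x$. These $t$ are Zariski dense in $\A^d_K$. The closure of the group in the statement thus contains $U^+$ and $U^-$.
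\end{proof}

\begin{lem}\label{lem vanish}
If $N$ is a vector group, then $H^1(X,\cN)=H^2(X,\cN)=0$. For any $X$-torus $\cT$, we have $H^2(X,\cT)=0$.
\end{lem}

\begin{proof}
An abelian sheaf on the small \'etale site of $X$ with zero generic stalk is a direct sum of skyscraper sheaves at closed points. Since $k$ is algebraically closed, it has no higher cohomology.

If $N$ is a vector group (the action of $G$ need not be linear), take for $u$ a group isomorphism $\mathbb{G}_{\mathrm{a},K}^d\to\cN_K$. Then \eqref{eq scale} gives an injective map of sheaves $\cO_X^d\to\cN$ whose cokernel has zero generic stalk. For $i\geq1$, the group $H^i(X,\cN)$ is therefore a quotient of $H^i(X,\cO_X^d)=0$.

Let now $j:\spec K\to X$ be the generic point. A torus over an algebraic extension of $K$ has no higher Galois cohomology, since such a field is $C_1$ (cf.~\cite[X.7]{SerLF}). Hence $R^ij_*\cT_K=0$ and $H^i(X,j_*\cT_K)=H^i(K,\cT_K)=0$ for $i\geq1$. We conclude by noting that $\cT\to j_*\cT_K$ is injective and that its cokernel has zero generic stalk.
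\end{proof}

\subsection{Lifting stratified torsors}\label{sec lift}
We now apply the d\'evissage of \cite[\S3]{Spr} and \cite[\S3]{LA} to the group scheme $\pi$. No surjectivity is claimed at this stage.

\begin{pro}\label{pro lift}
Let $N$ be a normal $k$-subgroup of a $k$-group $G$. Then every homomorphism $\pi\to G/N$ lifts to a homomorphism $\pi\to G$.
\end{pro}

\begin{proof}
Let $(Q_n)$ be the corresponding pointed stratified $G/N$-torsor. It is enough to lift it to a stratified $G$-torsor, since the base point can then be lifted too.

\paragraph*{Commutative kernels:} Assume that $N$ is a finite commutative group, a vector group or a torus. Then $G/N$ acts on $N$, and we denote by $\cA_n$ the twist of $N$ by $Q_n$. The lifts of $Q_n$ to a $G$-torsor form a gerbe banded by $\cA_n$ (cf.~\cite[Ch.~IV]{Gir}). Thus a lift exists if $H^2(X_n,\cA_n)=0$, and $H^1(X_n,\cA_n)$ then acts simply transitively on the isomorphism classes of lifts. We claim that
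\[H^2(X_n,\cA_n)=0\quad\text{and}\quad H^1(X_{n+1},\cA_{n+1})\to H^1(X_n,\cA_n)\ \text{ is onto}.\]
Granting this, $Q_0$ has a lift, and every lift of $Q_n$ is the pullback of a lift of $Q_{n+1}$. We obtain a stratified lift by induction on $n$.

For finite $N$, the claim holds because an affine curve has cohomological dimension $\leq1$ (cf.~\cite[XIV, Cor.~3.2]{SGA4}) and $X_n\to X_{n+1}$ is a universal homeomorphism. For a vector group it follows from Lemma \ref{lem vanish}, and so does its first half for a torus.

Let then $N$ be a torus of dimension $d$. The group $(G/N)^\circ$ acts trivially on it, so $\cA_n$ is split by the finite \'etale cover $Y_n=Q_n/(G/N)^\circ$. The norm map $R_{Y_n/X_n}(\cA_n|_{Y_n})\to\cA_n$ is surjective and its kernel is a torus. By Lemma \ref{lem vanish} it induces a surjection $\pic(Y_n)^d\to H^1(X_n,\cA_n)$, and these maps commute with pullback. The image of $\pic(Y_{n+1})\to\pic(Y_n)$ contains $p\,\pic(Y_n)$. Finally, $\pic(Y_n)$ is divisible, since $Y_n$ is a union of smooth affine curves. The claim follows.

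\paragraph*{Arbitrary kernels:} We use induction on the pair $(\dim N,|\pi_0(N)|)$, ordered lexicographically. If $N'\subset N$ is a normal $k$-subgroup of $G$ such that $N'$ and $N/N'$ are both smaller than $N$, we may lift first to $G/N'$ and then to $G$. Taking $N'=N^\circ$, we may assume that $N$ is finite or connected.

Let $N$ be finite and nontrivial, and let $S$ be a nontrivial Sylow subgroup. By conjugacy of Sylow subgroups, the open subgroup $N_G(S)$ surjects onto $G/N$, with kernel $N_N(S)$. If this kernel is smaller than $N$, we are done by induction. Otherwise the center of $S$ is normal in $G$. Either it is equal to $N$, which is then commutative, or it can be taken as $N'$.

Let $N$ be connected, let $B$ be a Borel subgroup of $N$ and put $G_1=N_G(B)_{\mathrm{red}}$. By conjugacy of Borel subgroups, $G_1$ surjects onto $G/N$. The kernel is $B$, since $B$ is its own schematic normalizer in $N$. We may thus assume that $N$ is solvable. Taking for $N'$ the derived group, we reduce to the commutative case. Taking then the maximal torus, we reduce to a torus or a unipotent group. In the last case, the choice $N'=pN$ reduces us to a vector group.
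\end{proof}

\subsection{Twisting by sections of a group without characters}\label{sec twist}
A stratified torsor can be changed by composing its transition maps with automorphisms. Matzat and van der Put realize connected groups by making explicit choices of this kind. Here we start from an arbitrary torsor, and we find suitable automorphisms by a noetherian argument.

\begin{pro}\label{pro big}
Let $N$ be a connected normal $k$-subgroup of a $k$-group $G$, with $\widehat N=0$. For every homomorphism $\rho:\pi\to G$, there is a homomorphism $\rho':\pi\to G$ which is equal to $\rho$ modulo $N$ and whose image contains $N$.
\end{pro}

\begin{proof}
Let $(P_n,\sigma_n)$ be the pointed stratified torsor of $\rho$. The twist $\cN_n=P_n\times^GN$ is the group scheme of automorphisms of $P_n$ that induce the identity on $P_n/N$. Put $\Omega=\prod_{n\geq0}\cN_n(X_n)$. For $a=(a_n)\in\Omega$, the stratified torsor $(P_n,a_n\sigma_n)$, with the same base point, defines a homomorphism $\rho^a$ equal to $\rho$ modulo $N$. We will take $\rho'=\rho^a$ for a suitable $a$.

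\paragraph*{Horizontal subspaces:} Let $V$ be a representation of $G$ and let $E_n$ be the projective $R_n$-module $P_n\times^GV$. The maps $a_i\sigma_i$ for $i<n$ identify $E_n$ with an $R_n$-submodule $E_n^a$ of $E_0$ such that $R\otimes_{R_n}E_n^a=E_0$. We say that a $K$-subspace $L$ of $K\otimes_RE_0$ is \emph{$n$-horizontal for $a$} if it is spanned by elements of $E_n^a$. This condition depends only on $a_0,\dots,a_{n-1}$ and becomes stronger as $n$ grows. If it holds for all $n$, we say that $L$ is \emph{horizontal for $a$}.

Denote by $L(x)\subset V$ the fibre at $x$ of the subbundle $L\cap E_0$. The map $L\mapsto(L\cap E_n^a)_n$ is a bijection between horizontal subspaces and stratified subbundles. Hence $L\mapsto L(x)$ is a bijection between horizontal subspaces and subspaces of $V$ that are stable under $\rho^a$. We call $L$ \emph{good} if $L(x)$ is stable under $N$. This notion does not depend on $a$.

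\paragraph*{Removing one subspace:} Let $L$ be horizontal for $a$ and not good, and let $m\geq0$. We claim that one can change the single term $a_m$ so that $L$ is no longer horizontal.

Indeed, $L$ comes from a subbundle $L_m$ of $E_m$ which is part of a subobject of the stratified bundle $(E_n,a_n\sigma_n)_{n\geq m}$ on $X_m$. The stabilizer of $L_m$ is a closed subscheme of $\cN_m$ which does not contain the fibre at $x_m$. By flatness of $\cN_m$, it does not contain the generic fibre either. Lemma \ref{lem dense} gives then $b\in\cN_m(X_m)$ with $b(x_m)=1$ and $bL_m\neq L_m$. Replace $a_m$ by $b^{-1}a_m$. If $L$ were still horizontal, then $bL_m$ would also define a subobject of the original stratified bundle on $X_m$. This is impossible, since $bL_m$ and $L_m$ are distinct and have the same fibre at $x_m$.

\paragraph*{Removing a family of subspaces:} Fix a finite dimensional $k$-subspace $W$ of $E_0$ and an integer $d\geq1$. Let $\Phi\subset W^d$ be the Zariski open set of $d$-tuples that are linearly independent over $K$. Each point of $\Phi$ spans a subspace $L$. Let $Z_n(a)\subset\Phi$ be the set of points for which $L$ is $n$-horizontal for $a$, and put $Z(a)=\bigcap_nZ_n(a)$.

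The set $Z_n(a)$ is closed. To see this for $n\geq1$, let $c_\alpha\in K$ be the Pl\"ucker coordinates of a tuple with respect to a basis of $K_n\otimes_{R_n}E_n^a$. The tuple lies in $Z_n(a)$ if and only if its Pl\"ucker point is $K_n$-rational, that is,
\[c_\alpha c_\beta^{\,p^n-1}\in K_n\quad\text{for all }\alpha,\beta.\]
The left hand side is a polynomial map from $W^d$ to a finite dimensional $k$-subspace of $K$, and $K_n$ is a $k$-subspace of $K$. The condition is therefore closed.

We can now prove the following assertion.
\begin{quote}
$(*)$ For every $a\in\Omega$ and $m\geq0$, there exist $a'\in\Omega$ and $m'>m$ such that $a'_n=a_n$ for $n<m$ and all the points of $Z_{m'}(a')$ span good subspaces.
\end{quote}
Since $\Phi$ is noetherian, $Z(a)=Z_{m'}(a)$ for some $m'>m$. If all the points of this set span good subspaces, we take $a'=a$. Otherwise we pick one that does not and remove it by changing $a_{m'}$ as above. The new sequence $a''$ satisfies $Z(a'')\subset Z_{m'}(a'')=Z_{m'}(a)=Z(a)$, and the inclusion is strict. We then start again with $a''$. A strictly decreasing chain of closed subsets of $\Phi$ is finite, so the process stops. This proves $(*)$.

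\paragraph*{Conclusion:} Write the regular representation $\cO(G)$ as an increasing union of finite dimensional representations $V_1\subset V_2\subset\cdots$. Every closed subgroup scheme of $G$ is the stabilizer of a subspace of some $V_j$ (cf.~\cite[Thm.~4.27]{Mil} and its proof). For each $V_j$, the module $E_0$ has countable dimension over $k$. We can thus find a sequence of parameter spaces $\Phi_1,\Phi_2,\dots$ as above whose points span all the nonzero subspaces $L$, for all the $V_j$.

Applying $(*)$ to $\Phi_1,\Phi_2,\dots$ in turn, we get $a^{(i)}\in\Omega$ and $m_1<m_2<\cdots$ with two properties: $a^{(i+1)}$ agrees with $a^{(i)}$ in indices $<m_i$, and all the points of $Z_{m_i}(a^{(i)})\subset\Phi_i$ span good subspaces. Let $a$ be the sequence that agrees with each $a^{(i)}$ in indices $<m_i$. Then, for every $j$, all subspaces that are horizontal for $a$ are good. In other words, every subspace of $V_j$ that is stable under $\rho^a$ is stable under $N$. The image of $\rho^a$ is the stabilizer of such a subspace, so it contains $N$.
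\end{proof}

\section{Solution of embedding problems}\label{sec embedding}
For finite groups, Abhyankar's conjecture has the following stronger form, due to Pop (see also \cite{Har03}).

\begin{thm}[{\cite[Thm.~B]{Pop}}]\label{thm pop}
Let $F$ be a finite group and let $P$ be a normal subgroup such that $P=p(P)$. Then every surjection $\pi_1(X,x)\to F/P$ lifts to a surjection $\pi_1(X,x)\to F$.
\end{thm}

Our main result is the same statement for algebraic groups.

\begin{thm}\label{thm main}
Let $k\neq\Fbar_p$ be an algebraically closed field of characteristic $p$ and let $X$ be a smooth connected affine $k$-curve. Let
\[1\to N\to G\to G/N\to1\]
be an extension of $k$-groups such that $N=p(N)$. Then every surjection $\bar\rho:\pi\to G/N$ lifts to a surjection $\rho:\pi\to G$. In particular, \eqref{conj} holds for every $k$-group $G$.
\end{thm}

\begin{rem}
Theorem \ref{thm pop} is used in the proof, so we obtain no new proof of the finite case. The difference with the main result of \cite{Ern} is that no singular point is added. Some hypothesis on $N$ is then needed, as one sees by taking $X=\A^1$ and $G=N$ finite and nontrivial of order prime to $p$.
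\end{rem}

We need two preliminary results, both valid for any $k$. The first one is the form in which we use the reduction theorem of \cite{LA}.

\begin{lem}\label{lem split}
Let $1\to T\to E\to F\to1$ be an extension of a finite group of order $n$ by a $k$-torus. Then there is a homomorphism $E\to T\rtimes F$ which induces the identity on $F$ and $t\mapsto t^n$ on $T$.
\end{lem}

\begin{proof}
For a split torus, \cite[Thm.~3.2]{LA} gives a finite $k$-subgroup $E'$ of $E$ which surjects onto $F$ and meets $T$ inside the $n$-torsion subgroup $T[n]$. The image of $E'$ in $E/T[n]$ is a complement of $T/T[n]$, and the $n$-th power map identifies $T/T[n]$ with $T$ equivariantly.
\end{proof}

The second one says that the whole problem lies in the choice of a finite cover. Note that if $N$ is normal in $G$, then $\pi_0(G)$ acts by conjugation on the lattice $\widehat{N^\circ}$.

\begin{pro}\label{pro crit}
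Let $N$ be a normal $k$-subgroup of a $k$-group $G$ and put $F=\pi_0(G)$. Let $\bar\rho:\pi\to G/N$ and $\varphi:\pi\to F$ be surjections that induce the same map to $\pi_0(G/N)$, and let $Y\to X$ be the cover defined by $\varphi$. If $M=\widehat{N^\circ}$ is $Y$-admissible, then there is a surjection $\rho:\pi\to G$ lifting both $\bar\rho$ and $\varphi$.
\end{pro}

\begin{proof}
We proceed in four steps.

\paragraph*{Step 1: reduction to the case where $N^\circ$ is a torus.}
Let $N_1$ be the preimage in $N^\circ$ of the derived group of $N^\circ/R_u(N^\circ)$. It is a connected normal $k$-subgroup of $G$ without characters, and $T=N^\circ/N_1$ is a torus with $\widehat T=M$. A surjection $\pi\to G/N_1$ lifts to $G$ by Proposition \ref{pro lift}, and the lift can be made surjective by Proposition \ref{pro big}. We may thus assume that $N^\circ=T$. This torus is central in $G^\circ$.

\paragraph*{Step 2: a first lift.}
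The homomorphism $G\to F\times_{\pi_0(G/N)}G/N$ is surjective. Its kernel $G^\circ\cap N$ is open in $N$, hence smooth. By Proposition \ref{pro lift}, there is a homomorphism $\rho_0:\pi\to G$ lifting $(\varphi,\bar\rho)$. Put $H=\rho_0(\pi_Y)\subset G^\circ$. The image of $H$ in $G/N$ has finite index and $G/T\to G/N$ is finite. Thus $TH$ has the same dimension as $G$, and $TH=G^\circ$.

\paragraph*{Step 3: construction of a cocycle with values in $T$.}
Let $C\subset\pics(Y)$ be the group of characters of $\pi_Y$ that factor through $H$. It is finitely generated, so it spans a finite dimensional $\Q[F]$-submodule $C'$ of $\pics(Y)_\Q$. By Proposition \ref{pro adm}(1), there is an equivariant embedding $M_\Q\to\pics(Y)_\Q$ whose image meets $C'$ trivially. A nonzero multiple of it comes from a homomorphism $M\to\pics(Y)$. Summing the $F$-conjugates of the latter, we obtain an equivariant homomorphism
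\[\iota:M\to\pics(Y)\quad\text{such that}\quad\iota(\chi)\notin C\ \text{ for all }\chi\neq0.\]
It is injective, so it defines a surjection $\lambda:\pi_Y\to T$. By equivariance, $\ker\lambda$ is normal in $\pi$, and $\pi/\ker\lambda$ is an extension of $F$ by $T$ inducing the same action on $T$ as $G$ does. Let $n=|F|$. Lemma \ref{lem split} gives a homomorphism
\[(z,\varphi):\pi\to T\rtimes F\quad\text{such that}\quad z|_{\pi_Y}=\lambda^n.\]

\paragraph*{Step 4: twisting the first lift.}
Define $\rho(\gamma)=z(\gamma)\rho_0(\gamma)$. This is a homomorphism, because $z$ is a cocycle and $\rho_0(\gamma)$ acts on $T$ through $\varphi(\gamma)$. It still lifts $\bar\rho$ and $\varphi$, because $T\subset G^\circ\cap N$.

Let $I$ be the image of $(\lambda^n,\rho_0):\pi_Y\to T\times H$. It surjects onto $H$ with kernel $I\cap T$. If this kernel were not $T$, it would be killed by some nonzero $\chi\in M$. The character $\chi\circ\lambda^n=\iota(n\chi)$ would then factor through $H$, contrary to the choice of $\iota$. Hence $I=T\times H$ and $\rho(\pi_Y)=TH=G^\circ$. Since $\varphi$ is surjective, so is $\rho$.
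\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Put $F=\pi_0(G)$ and $M=\widehat{N^\circ}$, and let $P$ be the image of $N$ in $F$. Then $P=p(P)$ and $F/P=\pi_0(G/N)$. By Proposition \ref{pro crit}, it suffices to lift the surjection $\pi\to F/P$ induced by $\bar\rho$ to a surjection onto $F$ whose cover $Y$ makes $M$ admissible.

We first show that $M^P=0$. Let $\chi\in M^P$ be nonzero. Then $N/\ker\chi$ is a central extension of $\pi_0(N)$ by $\gm$. By Lemma \ref{lem split}, a nonzero multiple of $\chi$ extends to a character of $N$. But a character kills all elements of $p$-power order, so it is trivial on $N=p(N)$. This is a contradiction, since $M$ is torsion free.

We now replace the torus by a finite group. Choose a prime $\ell$ not dividing $p|F|$ and consider
\[A=M/\ell M,\qquad\tilde F=A\rtimes F.\]
Since $M^P=0$ and $\ell$ is prime to $|P|$, the coinvariants of $P$ on $A$ vanish, that is, $A=[P,A]$. The subgroup $p(A\rtimes P)$ is normal in $A\rtimes P$ and contains $P$, hence also $A$. Thus the kernel $A\rtimes P$ of $\tilde F\to F/P$ satisfies the hypothesis of Theorem \ref{thm pop}. We get a surjection $\pi_1(X,x)\to\tilde F$ lifting the given one onto $F/P$.

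Let $Y\to X$ be the cover defined by the quotient $F$ of $\tilde F$. By construction there is an $F$-equivariant surjection $\Lambda_\ell(Y)\to A$. Let $V$ be an irreducible constituent of $M_\Q$. Its idempotent $\varepsilon$ lies in $\Z_\ell[F]$ and $\varepsilon(M\otimes\Z_\ell)\neq0$, so that $\varepsilon A\neq0$. Hence $\varepsilon\Lambda_\ell(Y)\neq0$. As $\Lambda_\ell(Y)$ is torsion free, Proposition \ref{pro adm}(2) shows that $V$ is $Y$-admissible. This proves the first assertion.

Taking $N=p(G)$, we get the implication from right to left in \eqref{conj}. The other one is obvious.
\end{proof}

\section{Some classification results}\label{sec class}
We keep the same notations. Proposition \ref{pro crit} gives a criterion which is valid over any algebraically closed field of characteristic $p$.

\begin{cor}\label{cor crit}
A $k$-group $G$ occurs on $X$ if and only if there is a connected \'etale $\pi_0(G)$-cover $Y\to X$ such that $\widehat{G^\circ}$ is $Y$-admissible.
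\end{cor}

\begin{proof}
The condition is sufficient by Proposition \ref{pro crit} with $N=G$. Conversely, a surjection $\pi\to G$ defines a connected $\pi_0(G)$-cover $Y$ and a surjection $\pi_Y\to G^\circ$. The latter embeds $\widehat{G^\circ}$ equivariantly in $\pics(Y)$.
\end{proof}

\begin{thm}\label{thm list}
Assume that $k\neq\Fbar_p$ and put $s=2g+r-1$. A $k$-group $G$ occurs on $X$ if and only if one of the following holds:
\begin{enumerate}
\item $s=0$ (that is, $X\cong\A^1$) and $G=p(G)$;
\item $s=1$ (that is, $X\cong\gm$) and $G/p(G)$ is commutative with cyclic group of components;
\item $s\geq2$ and the group of components of $G/p(G)$ can be generated by $s$ elements.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm main} we may replace $G$ by $G/p(G)$. Unipotent elements lift along surjections by the Jordan decomposition. So $G$ has now no nontrivial unipotent element, $G^\circ$ is a torus, and $F=\pi_0(G)$ has order prime to $p$.

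The maximal prime-to-$p$ quotient of $\pi_1(X,x)$ is the prime-to-$p$ completion of a free group of rank $s$ (cf.~\cite[XIII, Cor.~2.12]{SGA1}). Hence a connected $F$-cover $Y$ exists if and only if $F$ can be generated by $s$ elements. In that case $\Lambda_\ell(Y)$ is the first homology, with coefficients in $\Z_\ell$, of a connected $F$-cover of a bouquet of $s$ circles. It is zero if $s=0$. For $s\geq1$, the cellular chain complex gives
\[\Lambda_\ell(Y)_\Q\cong\Q_\ell\oplus\Q_\ell[F]^{s-1}.\]
By Proposition \ref{pro adm}(2), no irreducible module is $Y$-admissible if $s=0$, only the trivial one is if $s=1$, and all of them are if $s\geq2$. We conclude by Corollary \ref{cor crit}, noting for $s=1$ that a central extension of a cyclic group is commutative.
\end{proof}

\begin{thm}\label{thm line}
Assume that $k=\Fbar_p$. Let $G$ be a $k$-group and put $F=\pi_0(G)$. Then $G$ occurs on $\A^1$ if and only if $F=p(F)$ and there is no irreducible constituent of $(\widehat{G^\circ})_\Q$ on which $F$ acts through a $p$-group (possibly trivial).
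\end{thm}

\begin{proof}
Let $V$ be an irreducible $\Q[F]$-module with a stable lattice $V_0$. A finite subgroup of the kernel of $\mathrm{GL}(V_0)\to\mathrm{GL}(V_0/pV_0)$ is a $p$-group. Hence $F$ acts on $V$ through a $p$-group if and only if all the composition factors of $V_0/pV_0$ are trivial.

Assume that $G$ occurs on $\A^1$. Then $F=p(F)$, since $\A^1$ has no nontrivial connected Galois cover of degree prime to $p$. Moreover $H^1_c(\A^1,\Z/p\Z)=0$. The second condition follows then from Corollary \ref{cor crit} and Proposition \ref{pro adm}(3).

Conversely, assume both conditions. By \cite{Ray} there is a connected \'etale $F$-cover of $\A^1$. Let $m$ be the prime-to-$p$ part of its ramification index at infinity and let $Y$ be its pullback by $t\mapsto t^m$. The cover $Y$ is connected, since $F$ has no nontrivial quotient of order prime to $p$. By Abhyankar's lemma, its inertia group $I$ at infinity is a $p$-group.

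Let $S$ be a nontrivial simple $\mathbb{F}_p[F]$-module. Then $S^F=0$, whereas $S^I\neq0$. If $j:\A^1\to\mathbb{P}^1$ denotes the inclusion, the cokernel of $j_!S\to j_*S$ is the skyscraper sheaf $S^I$ at infinity. We get an exact sequence
\[0=S^F\to S^I\to H^1_c(\A^1,S),\]
so that $H^1_c(\A^1,S)\neq0$. By Proposition \ref{pro adm}(3), the lattice $\widehat{G^\circ}$ is $Y$-admissible, and Corollary \ref{cor crit} applies.
\end{proof}

\begin{rems}
{\bf 1.} The hypothesis on $k$ in Theorem \ref{thm main} is necessary for every $p$. Let $T$ be the kernel of the product map $\gm^p\to\gm$ and let $G=T\rtimes\Z/p\Z$, where a generator $\tau$ permutes the coordinates cyclically. Every element of the coset $T\tau$ has order $p$, so $G=p(G)$. By Theorems \ref{thm list} and \ref{thm line}, this group occurs on $\A^1$ if and only if $k\neq\Fbar_p$. For $p=2$ it is R\"oscheisen's example.\\
{\bf 2.} Over $\Fbar_p$, the conclusion of Theorem \ref{thm main} still holds when $N^\circ$ has no characters, by Theorem \ref{thm pop} and Proposition \ref{pro crit}. For a general group and a curve other than $\A^1$, Corollary \ref{cor crit} and Proposition \ref{pro adm}(3) reduce the question to the nonvanishing of the groups $H^1_c(X,S)$ attached to finite covers. These groups depend on more than $g$ and $r$: already $H^1_c(X,\Z/p\Z)$ involves the $p$-rank of the completion of $X$. We do not give an explicit list in that case.
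\end{rems}

\end{document}
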